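\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\U}{\mathbb{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Polynomial integrals over subsets of unitary groups,
traces of products and the classical cost of quantum communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two players share unitary matrices $U_1,\ldots,U_m$ of size $d$. One holds those of odd index, the other those of even index, and they wish to estimate
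\[
d^{-1}\Tr(U_1U_2\cdots U_m).
\]
We show that for even $m\geq4$ the number of classical bits they must exchange is of exact order $d^{1-1/(m-1)}$. The same order holds for a single matrix coefficient of the product and every $m\geq3$.

We then prove that the vector in subspace problem has randomized communication complexity $\Theta(\sqrt d)$, which closes the gap between the lower bound of Klartag and Regev and the upper bound of Raz. The proofs apply a character expansion, like that of Weingarten calculus, to integrals against densities as large as $e^{cd}$, and control its leading term by a martingale inequality.
\end{abstract}

\section{Introduction}

This work grew out of two lower bounds in communication complexity. The first is due to Klartag and Regev \cite{KR}. Alice holds a unit vector $v$ in dimension $d$ and Bob holds a subspace $H$ of dimension $d/2$. They are promised that $v\in H$ or $v\in H^\perp$, and must decide which. This is the \emph{vector in subspace problem} of Kremer \cite{Kre}. One quantum message of $\lceil\log_2d\rceil$ qubits solves it, whereas by \cite{KR} a classical randomized protocol needs $\Omega(d^{1/3})$ bits, however many rounds it uses.

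The second is due to Arunachalam, Girish and Lifshitz \cite{AGL}. Alice holds unitary matrices $A,C$, Bob holds $B,D$, and they must decide whether
\[
d^{-1}\Tr(ABCD)
\]
is close to $1$ or to $0$. A quantum protocol does this with $O(\log d)$ qubits, all but one of which may be maximally mixed (the model of \cite{KL}). Classically, $\Omega(d^{1/2})$ bits are needed.

Neither bound is matched by a known protocol. For the vector in subspace problem Raz \cite{Raz} stated the upper bound $O(d^{1/2})$, and the problem of closing the gap is raised in \cite{KR}. The order $d^{1/2}$ was known to be correct for restricted protocols, such as those in which only Alice speaks (see \cite{Kre,GS}) and those of low rank \cite{Gru}. Raz's own two-message problem was left in \cite{Raz} between $d^{1/2}$ and $d^{3/4}$. These are the best bounds we know of. The separations of \cite{BS,SSW} are nearly optimal in terms of input length, but they concern other problems and do not give the dependence on the dimension of the quantum register. Here we determine all three complexities, as the first cases of one formula.

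One step of our method parallels the computation of unitary integrals by Collins \cite{Col}. There an integral is split over irreducible representations, and each piece is evaluated by averaging under conjugation. This puts the dimension $s_{\lambda,d}(1)$ in a denominator, and the growth of these denominators singles out a leading term for large $d$. A protocol of $L$ bits cuts its inputs into sets whose measure is typically $2^{-L}$, so we need such an expansion for integrals over arbitrary sets of exponentially small measure. It is obtained in Section \ref{s-int} (Theorems \ref{exact} and \ref{first}).

Estimating the leading term set by set gives only the exponent $1-2/m$, which for $m=3$ and $m=4$ is that of \cite{KR} and \cite{AGL}. In Section \ref{s-mart} we gain a factor $\sqrt L$ on this term (Theorem \ref{mart}). The idea of following conditional means as martingales, and of inserting messages that keep the covariances small, is due to Girish, Sinha, Tal and Wu \cite{GSTW}, who treated Fourier levels one and two of XOR functions. Our version covers all degrees, allows different degrees for the two players, and loses no logarithm.

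Section \ref{s-cost} contains the applications. The passage from one input distribution to another by small steps, each governed by a lowest order term, is in the spirit of \cite{RT,GRT}. Write $\tr=d^{-1}\Tr$. Objects of odd index belong to Alice and objects of even index to Bob. Theorems \ref{trace} and \ref{chain} say the following.

\begin{Thm*}
Fix $m$ and $0<\eps<1/2$. Each of the following problems has randomized communication complexity $\Theta(d^{1-1/(m-1)})$.
\begin{itemize}
\item[(i)] For even $m\geq4$ and unitary $U_1,\ldots,U_m$, decide whether $\tr(U_1\cdots U_m)$ is within $\eps$ of $1$ or within $\eps$ of $0$.
\item[(ii)] For $m\geq3$, unit vectors $u,v$ (of indices $1$ and $m$) and unitary $U_2,\ldots,U_{m-1}$, decide whether $\langle u,U_2\cdots U_{m-1}v\rangle$ is within $\eps$ of $1$ or within $\eps$ of $-1$.
\end{itemize}
\end{Thm*}

Thus the problem of \cite{AGL} has complexity $\Theta(d^{2/3})$, and that of \cite{Raz} has complexity $\Theta(d^{3/4})$. Corollary \ref{words} extends (i) to the trace of an arbitrary word. The exact promise of the vector in subspace problem needs a separate argument, given in Theorem \ref{vsp}.

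\begin{Thm*}
The vector in subspace problem in dimension $d$ has randomized communication complexity $\Theta(\sqrt d)$.
\end{Thm*}

\section{Integrals of polynomial functions against a bounded density}\label{s-int}

Throughout, $C$ and $c$ denote positive constants that may change from line to line. They depend only on $m$, and on $\eps$ when it is present.

\subsection{An exact formula}

Let $\U_d$, $d\geq3$, be the unitary group with its Haar probability measure. For a highest weight $\lambda$, let $\rho_\lambda$ be the irreducible representation, $\chi_\lambda$ its character and $s_\lambda$ its dimension. The computation of the Weingarten function in \cite{Col} rests on the averaging formula
\begin{equation}\label{avg}
\int_{\U_d}\rho_\lambda(U)B\rho_\lambda(U)^*\,dU=\frac{\Tr B}{s_\lambda}\,I .
\end{equation}
Together with the orthogonality of inequivalent representations, it says that the functions $\sqrt{s_\lambda}\,\rho_\lambda(U)_{ij}$ are orthonormal. For $F\in L^2(\U_d^k)$ put
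\[
\widehat F(\lambda)=\int F(U_1,\ldots,U_k)\,\rho_\lambda(U_1)\otimes\cdots\otimes\rho_\lambda(U_k)\,dU .
\]
Bessel's inequality then reads
\begin{equation}\label{bessel}
\sum_\lambda s_\lambda^k\,\|\widehat F(\lambda)\|_{\HS}^2\leq\|F\|_2^2 .
\end{equation}
We abbreviate the weight $(a,0,\ldots,0,-b)$ to $(a,b)$. Weyl's formula gives
\begin{equation}\label{dim}
s_{a,b}=\frac{d+a+b-1}{d-1}\binom{d+a-2}{a}\binom{d+b-2}{b}.
\end{equation}

Let $m=2k$. For $W\in\U_d$, let $\nu_W$ be the following law on $\U_d^m$. The matrices $U_1,\ldots,U_{m-1},R$ are independent and Haar distributed, and $U_m$ is determined by $U_1\cdots U_m=RWR^*$. Under $\nu_W$ the matrices of odd index are independent and Haar distributed, and so are those of even index. The mixture $\int\nu_W\,dW$ is the Haar measure of $\U_d^m$. We compare it with
\[
\nu'=\int_{\U_{d-1}}\nu_{W\oplus1}\,dW .
\]
Let $F=F(U_1,U_3,\ldots,U_{m-1})$ and $G=G(U_2,U_4,\ldots,U_m)$ be bounded measurable functions, and set
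\[
c_\lambda=\int_{\U_d^m}FG\,\chi_\lambda(U_1\cdots U_m)\,dU .
\]

\begin{Thm}\label{exact}
One has $|c_\lambda|\leq\|\widehat F(\lambda)\|_{\HS}\|\widehat G(\lambda)\|_{\HS}$, and
\[
\sum_\lambda s_\lambda^k|c_\lambda|\leq\|F\|_2\|G\|_2,\qquad
\int FG\,d\nu'=\sum_{a,b\geq0}c_{a,b}.
\]
\end{Thm}

\begin{proof}
Expand
\[
\chi_\lambda(U_1\cdots U_m)=\sum\rho_\lambda(U_1)_{i_1i_2}\rho_\lambda(U_2)_{i_2i_3}\cdots\rho_\lambda(U_m)_{i_mi_1}.
\]
Each index occurs once in an odd factor and once in an even factor. So $c_\lambda$ is the sum of the products of the entries of $\widehat F(\lambda)$ with those of $\widehat G(\lambda)$, matched by a bijection. The two inequalities follow from Cauchy--Schwarz and \eqref{bessel}.

The class function $p(W)=\int FG\,d\nu_W$ is continuous. Indeed $U_m=VRWR^*$ with $V=(U_1\cdots U_{m-1})^{-1}$, the tuple $(U_2,\ldots,U_{m-2},V)$ is Haar distributed and independent of $R$, and translation of $G$ in its last variable is continuous in $L^1$. Moreover $\int p\chi_\lambda=c_\lambda$. Since $|\chi_\lambda|\leq s_\lambda$, the series $\sum c_\lambda\overline{\chi_\lambda}$ converges uniformly, so its sum is $p$. Finally, by the branching rule, the mean of $\chi_\lambda$ over $\U_{d-1}$ is $1$ if $\lambda$ is of the form $(a,b)$ and $0$ otherwise.
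\end{proof}

\subsection{Moments of matrix coefficients}

For weights of small degree we need more than \eqref{bessel}.

\begin{Thm}\label{moments}
Let $q=a+b\geq1$, $k\geq1$ and
\[
h(U_1,\ldots,U_k)=\Tr\big(M\,\rho_{a,b}(U_1)\otimes\cdots\otimes\rho_{a,b}(U_k)\big),\qquad\|M\|_{\HS}=1 .
\]
Then $\|h\|_p\leq(e^2pq/d)^{kq/2}$ for every $p\geq2$.
\end{Thm}

We record first the form in which this is mostly used. Say that a function has \emph{height} $\ell$ if it is a probability density bounded by $e^\ell$. Such a function satisfies $\|F\|_2^2\leq e^\ell$.

\begin{Cor}\label{level}
If $F$ has height $\ell$ on $\U_d^k$ and $q=a+b\geq1$, then
\[
\|\widehat F(a,b)\|_{\HS}\leq\big(e^4(2q+\ell)/d\big)^{kq/2}.
\]
\end{Cor}

\begin{proof}
The left side is the supremum of $|\int Fh|$ over the functions $h$ of Theorem \ref{moments}. H\"older's inequality gives $|\int Fh|\leq e^{\ell/p}\|h\|_p$. Take $p=2+\ell/q$, so that $e^{\ell/p}\leq e^{kq}$.
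\end{proof}

Level inequalities of this strength are proved in \cite{EKLM} for all representations when $\ell$ is at most of order $\sqrt d$. We need larger $\ell$, but only the weights $(a,b)$. Like \cite{EKLM} and, earlier, \cite{MP}, we compare with Gaussian matrices.

\begin{proof}[Proof of Theorem \ref{moments}]
Realize $\rho=\rho_{a,b}$ on the subspace $\mathcal V$ of $(\C^d)^{\otimes a}\otimes(\overline{\C^d})^{\otimes b}$ generated by the highest weight vector $\xi=e_1^{\otimes a}\otimes\bar e_d^{\otimes b}$. The tensors of $\mathcal V$ are symmetric in each group of legs, and are killed by every contraction between the two groups. For a matrix $X$, let $\tilde\rho(X)$ be the compression of $X^{\otimes a}\otimes\overline X^{\otimes b}$ to $\mathcal V$. For unitary $U,U'$ one has $\tilde\rho(UXU')=\rho(U)\tilde\rho(X)\rho(U')$.

Let $X$ have independent complex Gaussian entries of variance $1/d$. In the polar decomposition $X=U|X|$, the matrix $U$ is Haar distributed and independent of $|X|$, whose law is invariant under conjugation. By \eqref{avg}, $E\tilde\rho(|X|)=\gamma I$ for a scalar $\gamma$. Evaluating on $\xi$ and using Jensen's inequality twice,
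\[
\gamma=E\big(|X|_{11}^a|X|_{dd}^b\big)\geq\exp\big(qE(\log|X|)_{11}\big)
=\exp\Big(\frac qd\,E\log|\det X|\Big).
\]
Now $d^d|\det X|^2$ is distributed as a product of independent Gamma variables $\Gamma_1,\ldots,\Gamma_d$ of shapes $1,\ldots,d$, and $E\log\Gamma_j\geq\log j-1$. Since $d!\geq(d/e)^d$, we get $E\log|\det X|\geq-d$. Hence $\gamma\geq e^{-q}$.

Take independent copies $X_i=U_i|X_i|$ and put
\[
\tilde h=\Tr\big(M\,\tilde\rho(X_1)\otimes\cdots\otimes\tilde\rho(X_k)\big).
\]
Then $E(\tilde h\mid U_1,\ldots,U_k)=\gamma^kh$, so $\|h\|_p\leq e^{kq}\|\tilde h\|_p$. As $\tilde h$ is a Gaussian polynomial of degree $kq$, hypercontractivity \cite[Ch.~5]{Jan} gives $\|\tilde h\|_p\leq(p-1)^{kq/2}\|\tilde h\|_2$.

It remains to compute $\|\tilde h\|_2$. For $A,B\in\mathrm{End}(\mathcal V)$, Wick's formula gives
\[
E\Big(\Tr(A\tilde\rho(X))\,\overline{\Tr(B\tilde\rho(X))}\Big)=a!\,b!\,d^{-q}\Tr(AB^*).
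\]
Indeed, a pairing inside one of the two traces produces a contraction and vanishes, and the $a!\,b!$ other pairings contribute equally by symmetry. By independence, $\|\tilde h\|_2^2=(a!\,b!\,d^{-q})^k\leq(q/d)^{kq}$.
\end{proof}

The same comparison applies to projections.

\begin{Lem}\label{proj}
Let $Q$ be a uniformly distributed orthogonal projection of rank $j$ in $\C^d$. Let $\theta$ be hermitian, with $\Tr\theta=0$ and $\|\theta\|_{\HS}=1$. Then $\|\Tr(\theta Q)\|_p^2\leq Cp(j+p)/d^2$ for $p\geq2$, with $C$ absolute.
\end{Lem}

\begin{proof}
Let $X=V(X^*X)^{1/2}$ be a standard complex Gaussian $d\times j$ matrix and take $Q=VV^*$. Since $V$ is independent of $X^*X$ and $EX^*X=dI$, we have $E(XX^*\mid Q)=dQ$. If $\theta$ has eigenvalues $\theta_i$, then $\Tr(\theta XX^*)$ has the law of $\sum_{i,l}\theta_i(|X_{il}|^2-1)$. By Bernstein's inequality its $L^p$ norm is at most $C(\sqrt{pj}+p)$. Conclude by Jensen's inequality.
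\end{proof}

\subsection{First order expansions}

\begin{Thm}\label{first}
Let $m=2k\geq4$, and let $F,G$ have height $\ell$ with $1\leq\ell\leq cd$. Then
\[
\Big|\int FG\,d\nu'-1-2\int FG\,\re\Tr(U_1\cdots U_m)\,dU\Big|\leq C(\ell/d)^m .
\]
\end{Thm}

\begin{proof}
The two subtracted terms are $c_{0,0}$ and $c_{1,0}+c_{0,1}$. By Theorem \ref{exact} we must bound the sum of the $|c_{a,b}|$ with $q=a+b\geq2$. Put $\delta=1/(16e^4)$ and assume $\ell\leq\delta d/4$.

If $2\leq q\leq\delta d$, then $e^4(2q+\ell)/d\leq1/4$, and Corollary \ref{level} gives
\[
|c_{a,b}|\leq\big(e^4(2q+\ell)/d\big)^{kq}\leq(3e^4q\ell/d)^m\,4^{-(q-2)} .
\]
There are $q+1$ weights of degree $q$, so these terms sum to at most $C(\ell/d)^m$.

If $q>\delta d$, then \eqref{dim} and the inequality $\binom{x+y}{x}\geq2^{\min(x,y)}$ give $s_{a,b}\geq2^{\delta d/2}$. By Theorem \ref{exact}, these terms sum to at most $2^{-\delta d}e^\ell\leq e^{-\delta d/4}\leq Cd^{-m}$.
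\end{proof}

We shall also use a complex version of the hyperplane estimate of \cite{KR}.

\begin{Prop}\label{funk}
Let $F,G$ have height $\ell$ on the unit sphere of $\C^d$, with $1\leq\ell\leq c\sqrt d$. If $(v,w)$ is a uniformly distributed orthonormal pair, then
\[
|E(F(v)G(w))-1|\leq C\ell^2/d .
\]
\end{Prop}

\begin{proof}
The space $L^2$ of the sphere is the sum of the spaces of harmonic polynomials of bidegree $(a,b)$, which carry pairwise inequivalent irreducible representations. Averaging over the unit sphere of $w^\perp$ therefore acts on each of them by a scalar, namely the value of the normalized zonal function at a point orthogonal to its pole. The zonal functions are given by Jacobi polynomials \cite{Fol}. The scalar is $0$ if $a\neq b$, and for $a=b$ it is
\[
\mu_a=\frac{P_a^{(d-2,0)}(-1)}{P_a^{(d-2,0)}(1)}=(-1)^a\binom{d+a-2}{a}^{-1}.
\]
So the quantity to be bounded is at most $\sum_{a\geq1}|\mu_a|\,\|F_a\|_2\|G_a\|_2$, where $F_a$ is the component of bidegree $(a,a)$.

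Regard $F$ as a function on $\U_d$. Then $\|F_a\|_2^2=s_{a,a}\|\widehat F(a,a)\|_{\HS}^2$. For $a<d$, formula \eqref{dim} and Corollary \ref{level} bound the $a$-th term by
\[
3\Big(\frac{2ed}{a}\Big)^a\Big(\frac{e^4(4a+\ell)}{d}\Big)^{2a}\leq3\Big(\frac{C_0(a+\ell^2)}{d}\Big)^a,
\qquad C_0=64e^9 .
\]
Put $\delta=1/(4C_0)$ and assume $\ell^2\leq\delta d$. For $a\leq\delta d$ the last bracket is at most $1/2$, so these terms sum to at most $C\ell^2/d$. For $a>\delta d$ we have $|\mu_a|\leq2^{-\delta d}$, so the other terms sum to at most $2^{-\delta d}e^\ell\leq C/d$.
\end{proof}

\section{A martingale inequality for protocols}\label{s-mart}

\subsection{Statement and consequences}

A deterministic \emph{protocol} of cost $L$ is a binary tree of depth at most $L$. At each inner node a designated player sends one bit, a measurable function of his or her input. Each leaf is marked as accepting or rejecting. The inputs that reach a given node form a product set $A\times B$, called a \emph{rectangle}.

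A randomized protocol is a deterministic one chosen by public randomness, with joint measurability in the randomness and the inputs. Its \emph{acceptance function} is the probability of accepting a given input. The \emph{complexity} of a problem is the least cost of a randomized protocol that is correct with probability at least $2/3$ on every admissible input. In estimation problems Alice announces the answer to herself, and only the exchanged bits are counted.

Let $\alpha,\beta:[1,\infty)\to(0,\infty)$ be nondecreasing functions such that, for some integer $D\geq0$,
\[
\alpha(Kp)\leq K^D\alpha(p),\qquad\beta(Kp)\leq K^D\beta(p)\qquad(K,p\geq1).
\]

\begin{Thm}\label{mart}
Let the inputs $x,y$ of Alice and Bob be independent. Let $\phi=\phi(x)$ and $\psi=\psi(y)$ be bounded centered random vectors in a finite dimensional Euclidean space. Assume that for every unit vector $\theta$ and every $p\geq2$,
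\[
\|\langle\theta,\phi\rangle\|_p^2\leq p\,\alpha(p),\qquad
\|\langle\theta,\psi\rangle\|_p^2\leq p\,\beta(p).
\]
If $\mathcal L$ is the leaf reached by a deterministic protocol of cost $L\geq1$, then
\[
E\Big(E\big(\langle\phi,\psi\rangle\mid\mathcal L\big)^2\Big)\leq C_D\,L\,\alpha(L)\beta(L),
\]
where $C_D$ depends only on $D$.
\end{Thm}

H\"older's inequality on each rectangle would give $L^2$ in place of $L$. We derive the cases that we need, and then turn to the proof.

\begin{Cor}\label{lead}
Let $f$ be the acceptance function of a randomized protocol of cost $L\geq1$. Let all vectors, unitary matrices and projections below be independent and uniformly distributed in dimension $d$.
\begin{itemize}
\item[(i)] For even $m$, $\ |E(f\re\Tr(U_1\cdots U_m))|\leq CL^{(m-1)/2}d^{-m/2}$.
\item[(ii)] For $m\geq3$, $\ |E(f\re\langle u,U_2\cdots U_{m-1}v\rangle)|\leq CL^{(m-1)/2}d^{-m/2}$.
\item[(iii)] If Alice holds a unit vector $v$ and Bob a projection $Q$ of rank $j$, then
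\[
\big|E\big(f\,(\|Qv\|^2-j/d)\big)\big|\leq CL\sqrt{j+L}\,/d^2 .
\]
\end{itemize}
\end{Cor}

\begin{proof}
Fix the public randomness. Then $f$ is a function of the leaf with values in $\{0,1\}$, so $|E(f\langle\phi,\psi\rangle)|\leq(C_DL\alpha(L)\beta(L))^{1/2}$.

In (i) and (ii), expand in coordinates. Each summation index occurs once in a factor of Alice and once in a factor of Bob. The quantity of interest is thus $\re\sum_I\phi_I\psi_I$, where the $\phi_I$ are distinct products of one entry from each of Alice's $k$ objects, and likewise for Bob's $m-k$ objects. This is a Euclidean inner product of $\phi$ and $\overline\psi$. In (ii) we regard $\bar u$ and $v$ as a row and a column of Haar unitary matrices. By Theorem \ref{moments} with $(a,b)=(1,0)$, we may take
\[
\alpha(p)=(e^2/d)^kp^{k-1},\qquad\beta(p)=(e^2/d)^{m-k}p^{m-k-1}.
\]

In (iii), take $\phi=vv^*-I/d$ and $\psi=Q-jI/d$ in the space of traceless hermitian matrices. Their inner product is $\|Qv\|^2-j/d$. Lemma \ref{proj} allows $\alpha(p)=C(1+p)/d^2$ and $\beta(p)=C(j+p)/d^2$.
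\end{proof}

\subsection{A refined protocol}

We insert additional messages into the protocol. They serve only for the analysis. Nodes of probability zero are discarded. At each node the inputs are still independent; let $a,b$ be the conditional means of $\phi,\psi$, and $S,T$ their conditional covariance operators. Each node also carries a counter $\ell$, equal to $L+2$ at the root. Let $\Lambda\geq2$ be a constant to be chosen. The rules are as follows.

\begin{itemize}
\item If $\sigma^2:=\|S\|>\Lambda\alpha(\ell)$, Alice makes a \emph{cleaning step}. With $\theta$ a unit eigenvector of $S$ for $\sigma^2$, she sends an integer $M$ nearest to $\langle\theta,\phi-a\rangle/\sigma$. The counter increases by $\delta=1+2\log(1+|M|)$.
\item If $\|T\|>\Lambda\beta(\ell)$, Bob makes a cleaning step in the same way.
\item Otherwise the next bit of the original protocol is sent, and the counter does not change. If no bit is left, the process stays at its node forever.
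\end{itemize}

At the root neither threshold is exceeded, by the case $p=2$ of the hypothesis. A message does not change the covariance of the silent player, and the thresholds never decrease. So the first two rules never compete, and
\begin{equation}\label{silent}
\|T\|\leq\Lambda\beta(\ell)\ \text{ whenever Alice speaks},\qquad
\|S\|\leq\Lambda\alpha(\ell)\ \text{ whenever Bob speaks}.
\end{equation}

Let $\F_t$ be the $\sigma$-field generated by the node at time $t$. It is finite, because $\phi$ and $\psi$ are bounded. The sequences $(a_t)$ and $(b_t)$ are martingales starting at $0$, and at each step at most one of them moves. Write $\Delta a_t=a_{t+1}-a_t$, and similarly for $b$.

In a cleaning step of Alice, $M$ determines $\langle\theta,\phi\rangle$ to within $\sigma/2$, and $|M|\leq2|\langle\theta,\phi-a\rangle|/\sigma$. Therefore
\begin{equation}\label{gain}
E(\|\Delta a_t\|^2\mid\F_t)\geq\tfrac34\sigma^2\geq\tfrac34\Lambda\alpha(\ell_t),\qquad
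E(M^2\mid\F_t)\leq4 .
\end{equation}
The same holds for Bob. Since both martingales are bounded, the expected number of cleaning steps is finite. Hence the original protocol is almost surely completed.

Put $\Omega(p)=p\,\alpha(p)\beta(p)$, so that $\Omega(Kp)\leq K^{2D+1}\Omega(p)$, and
\[
J_t=E\sum_{s<t}\Big(\beta(\ell_s)\|\Delta a_s\|^2+\alpha(\ell_s)\|\Delta b_s\|^2\Big).
\]

\begin{Lem}\label{qv}
One has $J_t\leq C_1E\,\Omega(\ell_t)$, where $C_1$ depends only on $D$.
\end{Lem}

\begin{proof}
The counter is nondecreasing, so
\[
E\big(\beta(\ell_{s+1})\|a_{s+1}\|^2\big)\geq E\big(\beta(\ell_s)\|a_s\|^2\big)+E\big(\beta(\ell_s)\|\Delta a_s\|^2\big),
\]
and likewise for $b$. Thus $J_t\leq E\big(\beta(\ell_t)\|a_t\|^2+\alpha(\ell_t)\|b_t\|^2\big)$.

Consider a node of probability $e^{-u}$ and put $p=\max(\ell,u)\geq2$. Both sides of its rectangle have probability at least $e^{-u}$. By H\"older's inequality, $\|a\|^2\leq e^2p\,\alpha(p)$ and $\|b\|^2\leq e^2p\,\beta(p)$. Hence
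\[
J_t\leq2e^2\,E\,\Omega(\max(\ell_t,u_t)).
\]

To compare $u$ with $\ell$, give a node the weight $2^{L-j}e^{-\ell}$, where $j$ is the number of original bits already sent. The root has weight at most $1$. Since $\sum_{M\in\mathbb Z}e^{-1}(1+|M|)^{-2}<1$, the children of a node weigh together at most as much as their parent. Therefore $\sum e^{-\ell}\leq1$, the sum being over the nodes at time $t$.

The nodes with $u\leq2\ell$ contribute at most $2^{2D+1}E\,\Omega(\ell_t)$ to the last expectation. A node with $u>2\ell$ contributes
\[
e^{-u}\Omega(u)\leq e^{-\ell}\,e^{-u/2}u^{2D+1}\Omega(1).
\]
These terms sum to at most a constant times $\Omega(1)$, and $\Omega(1)\leq E\,\Omega(\ell_t)$.
\end{proof}

\begin{Lem}\label{counter}
If $\Lambda$ is a large enough constant depending only on $D$, then $J_t\leq2C_1\Omega(L+2)$ for all $t$.
\end{Lem}

\begin{proof}
Only cleaning steps change the counter. By \eqref{gain}, the conditional moments of $\delta$ in such a step are bounded by constants depending only on their order. So there is $C_2=C_2(D)$ with
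\begin{align*}
E\big(\Omega(\ell_{s+1})-\Omega(\ell_s)\mid\F_s\big)
&\leq\Omega(\ell_s)\,E\big((1+\delta/\ell_s)^{2D+1}-1\mid\F_s\big)\\
&\leq C_2\,\alpha(\ell_s)\beta(\ell_s).
\end{align*}
Again by \eqref{gain}, this is at most $\frac{4C_2}{3\Lambda}\beta(\ell_s)E(\|\Delta a_s\|^2\mid\F_s)$ if the step is Alice's, and symmetrically if it is Bob's. Summing and using Lemma \ref{qv},
\[
E\,\Omega(\ell_t)\leq\Omega(L+2)+\frac{4C_2}{3\Lambda}J_t
\leq\Omega(L+2)+\frac{4C_1C_2}{3\Lambda}E\,\Omega(\ell_t).
\]
All terms are finite, and $C_1,C_2$ do not depend on $\Lambda$. With $\Lambda=\max(2,3C_1C_2)$ we obtain $E\,\Omega(\ell_t)\leq2\Omega(L+2)$. Apply Lemma \ref{qv} once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mart}]
By conditional independence, $E(\langle\phi,\psi\rangle\mid\F_t)=\langle a_t,b_t\rangle$. Consider
\[
V_t=\langle a_t,b_t\rangle^2+\langle b_t,S_tb_t\rangle+\langle a_t,T_ta_t\rangle,\qquad V_0=0 .
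\]
Suppose that Alice speaks at time $t$, so that $b$ and $T$ do not change. The first two terms add up to $E(\langle\phi,b_t\rangle^2\mid\F_t)$, and their sum is conserved in conditional mean. The third term increases in conditional mean by $E(\langle\Delta a_t,T_t\Delta a_t\rangle\mid\F_t)$. By \eqref{silent} this is at most $\Lambda\beta(\ell_t)E(\|\Delta a_t\|^2\mid\F_t)$. The case of Bob is symmetric. Hence
\[
E\langle a_t,b_t\rangle^2\leq EV_t\leq\Lambda J_t\leq2\Lambda C_1\Omega(L+2)\leq C_D\,\Omega(L).
\]
Let $t\to\infty$. The leaf $\mathcal L$ is measurable with respect to $\F_\infty$, so martingale convergence and Jensen's inequality finish the proof.
\end{proof}

\section{Large dimension behaviour of the communication cost}\label{s-cost}

\subsection{An upper bound}

The following bound is stated in \cite{Raz} for the problems that correspond to $m=3$ and $m=5$. Our protocol iterates a sign quantization of the kind used in \cite{KNR}.

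\begin{Prop}\label{upper}
Let $m\geq3$ and $\eps>0$. Let unit vectors $u,v\in\C^d$, of indices $1$ and $m$, and contractions $X_2,\ldots,X_{m-1}$ be held alternately. Then $\langle u,X_2\cdots X_{m-1}v\rangle$ can be estimated to within $\eps$ with $Cd^{1-1/(m-1)}$ bits. For even $m$, the same holds for $\tr(U_1\cdots U_m)$.
\end{Prop}

\begin{proof}
We may assume $d$ large. The real and imaginary parts are treated in the same way, so we work in $\mathbb R^{2d}$ and call the real inner product $\tau$. Let $n\leq d$. To transmit a vector $x$, a player sends the signs $\omega_i$ of $\langle g_i,x\rangle$, where $g_1,\ldots,g_n$ are fresh public standard Gaussian vectors. Both players then know
\[
z=\sqrt{\pi/2}\;n^{-1}\sum_i\omega_ig_i .
\]
The vector $\|x\|z$ has mean $x$ and covariance at most $\frac{\pi}{2n}\|x\|^2I$.

Put $x_0=v$. For $1\leq j\leq m-1$, let $z_j$ result from transmitting $x_{j-1}$, and let $y_j=\|x_{j-1}\|z_j$. For $j\leq m-2$ put $x_j=X_{m-j}y_j$. The signs depend only on the direction of $x_j$, which is that of $X_{m-j}z_j$ and is known to the owner of $X_{m-j}$. (If $x_j=0$, the estimator below vanishes whatever is sent.) We have $E\|x_j\|^2\leq(1+\pi d/n)^j$.

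The error $\langle u,y_{m-1}\rangle-\tau$ is a sum of martingale differences $\langle w_j,y_j-x_{j-1}\rangle$, with deterministic vectors $w_j$ of norm at most $1$. Its second moment is thus at most
\[
\frac{\pi}{2n}\sum_{j=0}^{m-2}(1+\pi d/n)^j\leq Cd^{m-2}n^{1-m}.
\]
This is as small as we wish if $n$ is a large multiple of $d^{1-1/(m-1)}$. Finally,
\[
\langle u,y_{m-1}\rangle=\langle u,z_{m-1}\rangle\prod_{j=1}^{m-2}\|X_{m-j}z_j\| .
\]
Each factor is known to one player. As $E\|z_j\|^2\leq\pi d$, all factors are at most $d$ in modulus with probability $1-o(1)$. Bob sends his factors to precision $d^{-m}$, which costs $O(\log d)$ bits and adds an error $o(1)$.

For the trace, let $w$ be a public uniform unit vector. For unitary $W$ one has $E|\langle w,Ww\rangle-\tr W|^2\leq1/d$. So it suffices to take $u=U_1^*w$ and $v=U_mw$.
\end{proof}

\subsection{Traces of products}

\begin{Thm}\label{trace}
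Let $m\geq4$ be even and $0<\eps<1/2$. Deciding whether
\[
|\tr(U_1\cdots U_m)-1|\leq\eps\qquad\text{or}\qquad|\tr(U_1\cdots U_m)|\leq\eps
\]
has complexity $\Theta(d^{1-1/(m-1)})$.
\end{Thm}

\begin{Rem}
Multiplying each $U_i$ by a phase of argument at most $\pi/d$ brings it into $SU(d)$ and changes the normalized trace by $O(1/d)$. So the theorem also holds in $SU(d)$, the setting of \cite{AGL}. It is likewise unaffected by rounding the entries to $O(\log d)$ bits.
\end{Rem}

The lower bound rests on one step of a chain of distributions.

\begin{Lem}\label{step}
Let $f$ be the acceptance function of a protocol of cost $L\geq1$ on $\U_d^m$, with $L+\log d\leq cd$. Then
\[
\Big|\int f\,d\nu'-\int f\,dU\Big|\leq C\,\frac{L^{(m-1)/2}}{d^{m/2}}+C\Big(\frac{L+\log d}{d}\Big)^m .
\]
\end{Lem}

\begin{proof}
Fix the public randomness, so that $f$ is the indicator of a disjoint union of at most $2^L$ rectangles. Put $\ell=L+(m+1)\log d$ and consider
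\begin{equation}\label{three}
\int f\,d\nu'-\int f\,dU-2\int f\re\Tr(U_1\cdots U_m)\,dU .
\end{equation}
Under $\nu'$ the input of each player is Haar distributed. So the rectangles with a side of measure less than $e^{-\ell}$ contribute at most $(2d+2)2^Le^{-\ell}\leq4d^{-m}$ to \eqref{three}. For every other rectangle, apply Theorem \ref{first} to the normalized indicators of its sides. Its contribution is at most $C(\ell/d)^m$ times its Haar measure. Thus \eqref{three} is at most $C(\ell/d)^m$ in modulus, and Corollary \ref{lead}(i) bounds its last term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
The upper bound is Proposition \ref{upper}. Suppose that a protocol of cost $L=\lceil\eta d^{1-1/(m-1)}\rceil$ solves the problem, accepting in the first case. Let $P(W)$ be its acceptance probability under $\nu_W$, and set
\[
p_n=\int_{\U_n}P(W\oplus I_{d-n})\,dW .
\]
For Haar distributed $W$ one has $E|\tr W|^2=d^{-2}$, so $p_d\leq1/3+o(1)$. For $n_0=\lfloor\eps d/2\rfloor$ the first case always holds, so $p_{n_0}\geq2/3$.

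For $n_0<n\leq d$ define a protocol on $\U_n^m$ as follows. The players draw public independent Haar matrices $R_1,\ldots,R_m\in\U_d$ and put $R_{m+1}=R_1$. They run the given protocol on the matrices $R_i(U_i\oplus I_{d-n})R_{i+1}^*$. If $U_1\cdots U_m=W$, this tuple has law $\nu_{W\oplus I}$. The two integrals of Lemma \ref{step}, in dimension $n$, are therefore $p_{n-1}$ and $p_n$. Summing over $n$,
\[
\tfrac13-o(1)\leq p_{n_0}-p_d\leq C\,\frac{L^{(m-1)/2}}{d^{m/2-1}}+C\,\frac{(L+\log d)^m}{d^{m-1}} .
\]
The first term on the right is $C\eta^{(m-1)/2}+o(1)$, and the second is $O(d^{-1/(m-1)})$. For small $\eta$ and large $d$ this is a contradiction.
\end{proof}

Letters may also be repeated. Let $w$ be a cyclically reduced word of length $K$ in unitary matrices and their inverses, each matrix being held by one player. Let $m$ be the number of changes of owner when $w$ is read cyclically.

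\begin{Cor}\label{words}
If $m\geq4$ and $0<\eps\leq1/(12K)$, estimating $\tr w$ to within $\eps$ has complexity $\Theta(d^{1-1/(m-1)})$, with constants depending on $w$ and $\eps$. In particular the order is $d^{2/3}$ for $\tr(UVU^*V^*)$.
\end{Cor}

\begin{proof}
Rotate $w=x_1^{\eps_1}\cdots x_K^{\eps_K}$ so that it consists of $m$ runs of letters with the same owner, the first being Alice's. Multiplying out each run gives the upper bound.

For the lower bound let $U_1,\ldots,U_m\in\U_n$, with $n=\lfloor d/K\rfloor$. Put $M_i=U_j$ if the $j$-th run begins at position $i$, and $M_i=I$ otherwise. For $|z|=1$, assign to each letter a $K\times K$ block matrix, in such a way that $x_i^{\eps_i}$ has the block $zM_i$ in position $(i,i+1)$, indices being taken modulo $K$. Since $w$ is cyclically reduced, no letter receives two blocks in one row or one column. Complete each letter to a unitary block permutation matrix with identity blocks, and pad with the identity to dimension $d$. Each player can do this alone.

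Then $\Tr w$ is a Laurent polynomial in $z$ with exponents in $[-K,K]$. A closed path contributes to $z^K$ only if it goes once forward around the cycle. So this coefficient is $r\Tr(U_1\cdots U_m)$, for an integer $r\geq1$ depending only on $w$. It is a discrete Fourier coefficient of the values at the $(2K+1)$-th roots of unity. Estimate each of these values a bounded number of times, and take medians of real and imaginary parts. With probability $2/3$ this determines $\tr(U_1\cdots U_m)$ to within $\sqrt2\,\eps d/n<1/4$. Now apply Theorem \ref{trace} with gap parameter $1/5$.
\end{proof}

\subsection{Matrix coefficients}

\begin{Thm}\label{chain}
Let $m\geq3$, $0<\eps<1$ and $\tau=\langle u,U_2\cdots U_{m-1}v\rangle$. Deciding whether $|\tau-1|\leq\eps$ or $|\tau+1|\leq\eps$ has complexity $\Theta(d^{1-1/(m-1)})$.
\end{Thm}

This determines the classical cost of passing a quantum register back and forth. Let $r\geq1$ and let $d$ be even. Suppose that a unit vector $x$, unitary matrices $T_2,\ldots,T_r$ and a projection $Q$ of rank $d/2$ are held alternately, in this order. With $r$ quantum messages the players can measure $y=T_r\cdots T_2x$ against $Q$.

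\begin{Cor}\label{rounds}
For $0<\vartheta<1/\sqrt2$, deciding whether $y$ is within distance $\vartheta$ of the range of $Q$ or of its kernel has complexity $\Theta(d^{1-1/(2r)})$, with constants depending on $r$ and $\vartheta$. For $r=2$ this is the problem of Raz \cite{Raz}.
\end{Cor}

\begin{proof}
The question is whether $\langle y,(2Q-I)y\rangle$ is at least $1-2\vartheta^2$ or at most $-1+2\vartheta^2$. Proposition \ref{upper} with $m=2r+1$ gives the upper bound. Conversely, given an instance of Theorem \ref{chain} in dimension $d/2$ with $m=2r+1$ and $\eps=2\vartheta^2$, take
\[
x=\frac{u\oplus v}{\sqrt2},\qquad T_i=U_i^*\oplus U_{m+1-i},\qquad
2Q-I=\begin{pmatrix}0&U_{r+1}\\U_{r+1}^*&0\end{pmatrix}.
\]
The owners are the right ones because $m$ is odd, and $\langle y,(2Q-I)y\rangle=\re\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
Only the lower bound remains. Given a protocol of cost $L$, let the players first replace their inputs by $R_1u$, $R_{i-1}U_iR_i^*$ and $R_{m-1}v$, with public independent Haar matrices $R_i$. The law of the new input depends only on $\tau$. So the acceptance probability is a measurable function $P(\tau)$ on the unit disc, which we extend by zero.

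Let $n=d-2$, $\kappa=\eps/2$ and $s\in[-1,1]$. From an input $(u',U_i',v')$ in dimension $n$, with coefficient $\tau'$, form
\begin{gather*}
u=\sqrt\kappa\,u'\oplus\sqrt{1-\kappa}\,(1,0),\qquad U_i=U_i'\oplus I_2,\\
v=\sqrt\kappa\,v'\oplus\sqrt{1-\kappa}\,\big(s,\sqrt{1-s^2}\big).
\end{gather*}
Then $\tau=\kappa\tau'+(1-\kappa)s$. For each $s$ we thus have a protocol of cost $L$ in dimension $n$, with acceptance function $f_s=P(\kappa\tau'+(1-\kappa)s)$.

For uniform independent inputs, $\tau'$ has the density $\frac{n-1}{\pi}(1-|z|^2)_+^{n-2}$, which is $C^1$ for $n\geq4$. Put $g(s)=Ef_s$. For $s=\pm1$ the promise always holds, so $|g(1)-g(-1)|\geq1/3$. Translating the variable of integration and differentiating the density,
\[
g'(s)=\frac{1-\kappa}{\kappa}\,2(n-2)\,E\Big(f_s\,\frac{\re\tau'}{1-|\tau'|^2}\Big).
\]
Removing the denominator changes the expectation by at most
\[
E\big(|\tau'|^3/(1-|\tau'|^2)\big)=O(n^{-3/2}).
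\]
By Corollary \ref{lead}(ii),
\[
|g'(s)|\leq CL^{(m-1)/2}d^{1-m/2}+Cd^{-1/2}.
\]
Integrating over $[-1,1]$ gives $L\geq cd^{1-1/(m-1)}$ for large $d$.
\end{proof}

\subsection{The vector in subspace problem}

The constant in the previous proof degenerates as $\eps\to0$. To reach the exact promise we vary the rank of Bob's projection instead.

\begin{Thm}\label{vsp}
Let $d$ be even. Alice holds a unit vector $v$, and Bob an orthogonal projection $Q$ of rank $d/2$, in $\C^d$ or in $\mathbb R^d$. Deciding whether $Qv=v$ or $Qv=0$ has complexity $\Theta(\sqrt d)$.
\end{Thm}

\begin{proof}
The upper bound is Proposition \ref{upper} for $\langle v,Qv\rangle$. A complex instance is a real instance of twice the dimension, and instances can be padded. So it is enough to prove the lower bound over $\C$.

Take a protocol of cost $L=\lceil\eta\sqrt d\rceil$. After a public Haar rotation of both inputs, its acceptance probability is a function $P(t)$ of $t=\|Qv\|^2$, and $|P(1)-P(0)|\geq1/3$. Let $n=\lfloor d/4\rfloor$. For $1\leq j\leq n$, let $p_j$ be the mean of $P$ under the law $\mathrm{Beta}(j,n)$, and let $p_0=P(0)$.

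A unit vector and a projection of rank $j$ in $\C^{n+j}$ can be padded to dimension $d$ and rank $d/2$ without changing $t$. This gives a protocol of cost $L$ on such pairs, with acceptance function $P(t)$. When the two are uniform and independent, $t$ has law $\mathrm{Beta}(j,n)$. The law $\mathrm{Beta}(j+1,n)$ has density $(n+j)t/j$ with respect to it. By Corollary \ref{lead}(iii), for $1\leq j<n$,
\[
|p_{j+1}-p_j|=\frac{n+j}{j}\,\Big|E\Big(P(t)\Big(t-\frac{j}{n+j}\Big)\Big)\Big|
\leq C\,\frac{L\sqrt{j+L}}{nj}.
\]
Summing,
\begin{equation}\label{bulk}
|p_n-p_1|\leq C\,\frac{L}{\sqrt n}+C\,\frac{L^{3/2}\log n}{n}\leq C\eta+o(1).
\end{equation}

For the first step, let Bob's projection be $ww^*$ in $\C^{n+1}$. Then $p_1$ is the acceptance probability for independent uniform $v,w$, and $p_0$ is that for a uniform orthonormal pair. Fix the public randomness and put $\ell=L+\log n$. In both cases $v$ and $w$ are each uniform, so the rectangles with a side of measure less than $e^{-\ell}$ have total mass at most $2^Le^{-\ell}\leq1/n$. If $\eta$ is small, Proposition \ref{funk} applies to all the other rectangles. Hence
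\begin{equation}\label{edge}
|p_1-p_0|\leq C\ell^2/n\leq C\eta^2+o(1).
\end{equation}

By \eqref{bulk} and \eqref{edge}, $|p_n-P(0)|\leq C\eta+o(1)$. Replacing $Q$ by $I-Q$ turns $P(t)$ into $P(1-t)$. It leaves $p_n$ unchanged, because $\mathrm{Beta}(n,n)$ is symmetric. So also $|p_n-P(1)|\leq C\eta+o(1)$. For small $\eta$ and large $d$ this contradicts $|P(1)-P(0)|\geq1/3$.
\end{proof}

\section{Conclusion and values of the exponents}

\subsection{Conclusion}

Two questions are left open. Theorem \ref{trace} allows any fixed $\eps>0$, but does not cover the exact promise $U_1\cdots U_m=I$. Our chain of distributions stops at a dimension proportional to $d$, and we do not know an analogue for traces of the device used in Theorem \ref{vsp}. Also, our constants depend on $m$. It would be interesting to know how fast $m$ must grow with $d$ for the complexity to be of order $d$.

\subsection{Values for small $m$}

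The table compares the first cases with the earlier lower bounds quoted in the introduction. Each of these problems has a quantum protocol with $O(\log d)$ qubits.
\[
\begin{array}{c|l|l|c}
m&\text{problem}&\text{earlier lower bound}&\text{exact order}\\ \hline
3&\text{vector in subspace}&d^{1/3}\ \text{\cite{KR}}&d^{1/2}\\
4&\tr(ABCD)&d^{1/2}\ \text{\cite{AGL}}&d^{2/3}\\
5&\text{Raz's problem}&d^{1/2}\ \text{\cite{Raz}}&d^{3/4}\\
6&\tr(U_1\cdots U_6)&&d^{4/5}
\end{array}
\]

\begin{thebibliography}{GSTW23}

\bibitem[AGL23]{AGL} S. Arunachalam, U. Girish and N. Lifshitz. One clean qubit suffices for quantum communication advantage. arXiv:2310.02406, 2023.

\bibitem[BS21]{BS} N. Bansal and M. Sinha. $k$-Forrelation optimally separates quantum and classical query complexity. In \emph{Proc. STOC}, 2021.

\bibitem[Col03]{Col} B. Collins. Moments and cumulants of polynomial random variables on unitary groups, the Itzykson--Zuber integral, and free probability. \emph{Int. Math. Res. Not.}, (17):953--982, 2003.

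\bibitem[EKLM24]{EKLM} D. Ellis, G. Kindler, N. Lifshitz and D. Minzer. Product mixing in compact Lie groups. arXiv:2401.15456, 2024.

\bibitem[Fol75]{Fol} G. B. Folland. Spherical harmonic expansion of the Poisson--Szeg\H{o} kernel for the ball. \emph{Proc. Amer. Math. Soc.}, 47:401--408, 1975.

\bibitem[GRT22]{GRT} U. Girish, R. Raz and A. Tal. Quantum versus randomized communication complexity, with efficient players. \emph{Comput. Complexity}, 31, 2022.

\bibitem[Gru17]{Gru} U. Grupel. Sampling on the sphere by mutually orthogonal subspaces. In \emph{Proc. SODA}, 2017.

\bibitem[GS19]{GS} D. Gosset and J. Smolin. A compressed classical description of quantum states. In \emph{Proc. TQC}, 2019.

\bibitem[GSTW23]{GSTW} U. Girish, M. Sinha, A. Tal and K. Wu. Fourier growth of communication protocols for XOR functions. In \emph{Proc. FOCS}, 2023.

\bibitem[Jan97]{Jan} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

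\bibitem[KL21]{KL} H. Klauck and D. Lim. The power of one clean qubit in communication complexity. In \emph{Proc. MFCS}, 2021.

\bibitem[KNR99]{KNR} I. Kremer, N. Nisan and D. Ron. On randomized one-round communication complexity. \emph{Comput. Complexity}, 8:21--49, 1999.

\bibitem[KR11]{KR} B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. In \emph{Proc. STOC}, 2011.

\bibitem[Kre95]{Kre} I. Kremer. \emph{Quantum Communication}. Master's thesis, Hebrew University of Jerusalem, 1995.

\bibitem[MP81]{MP} M. B. Marcus and G. Pisier. \emph{Random Fourier Series with Applications to Harmonic Analysis}. Princeton University Press, 1981.

\bibitem[Raz99]{Raz} R. Raz. Exponential separation of quantum and classical communication complexity. In \emph{Proc. STOC}, 1999.

\bibitem[RT19]{RT} R. Raz and A. Tal. Oracle separation of BQP and PH. In \emph{Proc. STOC}, 2019.

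\bibitem[SSW21]{SSW} A. A. Sherstov, A. A. Storozhenko and P. Wu. An optimal separation of randomized and quantum query complexity. In \emph{Proc. STOC}, 2021.

\end{thebibliography}

\end{document}
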